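# A depth hierarchy for Frege refutations of 3-CNFs, and the separation of relativized bounded arithmetic by NP search problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge1$ we construct 3-CNFs in $n$ variables that have depth-$d$ Frege refutations of polynomial size but require size $2^{n^{\Omega(1/d)}}$ in depth $d-1$. The lower bound holds even with an extra bottom layer of fan-in $n^{\Omega(1/d)}$. We deduce that for every $k$ the theory $T^{k+1}_2(\alpha)$ proves more NP search problems total than $T^k_2(\alpha)$. The proof uses an operation on CNFs that raises the required proof depth by one, together with a switching lemma for this operation.

## 1. Introduction

### 1.1 The problem and previous results

Let $T^k_2(\alpha)$ be Buss's theory of $\Sigma^b_k$ induction, in the language $\mathrm{PV}(\alpha)$ of polynomial-time functions with an oracle $\alpha$. Let $T_2(\alpha)$ be the union of these theories. A $\forall\Sigma^b_1(\alpha)$ sentence says that an NP search problem is total. The work of Kołodziejczyk and Thapen [KT] is motivated by the following question.

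> Does $T^{k+1}_2(\alpha)$ prove more $\forall\Sigma^b_1(\alpha)$ sentences than $T^k_2(\alpha)$, for every $k$?

Its propositional form asks for CNFs of polylogarithmic width on which one more level of depth gives Frege proofs a more than quasipolynomial speed-up. Thapen [T, §1.4] calls this "the major open problem in this area"; see also [P]. The best previous results known to us are these.

* Krajíček [Kr] separated consecutive Frege depths, with a quasipolynomial upper bound and an exponential lower bound, but the depth of his formulas grows with the depth of the proofs. Similarly, the theories $T^k_2(\alpha)$ were separated by sentences whose complexity grows with $k$ [BK].
* For formulas of fixed depth, Impagliazzo and Krajíček [IK] obtained a superpolynomial separation. It is only quasipolynomial, so it does not separate the theories.
* Segerlind, Buss and Impagliazzo [SBI] and Razborov [R2] proved $\mathrm{Res}(k)$ lower bounds for the weak pigeonhole principle, which has quasipolynomial bounded-depth refutations. These bounds require $k=o(\log n)$.
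* Chiari and Krajíček [CK] separated $T^1_2(\alpha)$ from $T^2_2(\alpha)$ by a $\forall\Sigma^b_1(\alpha)$ sentence. Kołodziejczyk and Thapen [KT] showed that the approximate counting theory $\mathrm{APC}_2(\alpha)$ does not prove all $\forall\Sigma^b_1(\alpha)$ consequences of $T^2_2(\alpha)$.

It remained possible that $T^2_2(\alpha)$ proves every $\forall\Sigma^b_1(\alpha)$ consequence of $T_2(\alpha)$.

### 1.2 New results

We use the usual Tait-style calculus. *Formulas* are literals and expressions $\bigvee\Phi$ and $\bigwedge\Phi$, where $\Phi$ is a finite, possibly empty, set of formulas. Negation is defined by De Morgan's laws. A *line* is a finite set of formulas, read as a disjunction. In a derivation from a CNF $F$, each line $\Gamma$ is justified in one of the following ways.

* *Initial:* $\Gamma$ includes a clause of $F$ or a pair $y,\neg y$.
* *Weakening:* an earlier line is a subset of $\Gamma$.
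* *Cut:* for some $\varphi$, there are earlier lines contained in $\Gamma\cup\{\varphi\}$ and in $\Gamma\cup\{\neg\varphi\}$.
* *Or:* $\bigvee\Phi\in\Gamma$ and an earlier line is contained in $\Gamma\cup\Phi$.
* *And:* $\bigwedge\Phi\in\Gamma$ and, for each $\varphi\in\Phi$, an earlier line is contained in $\Gamma\cup\{\varphi\}$.

A *refutation* ends with the empty line. Its *size* is its number of symbols, and its *depth* is the largest depth of a formula in it. Literals have depth 0, so depth 0 is resolution.

We define *$w$-depth* like depth, except that conjunctions and disjunctions of at most $w$ literals also have $w$-depth 0. Thus $w$-depth 0 includes $\mathrm{Res}(w)$.

**Theorem 1.** There is an absolute constant $c$ such that, for all integers $d\ge1$ and $w\ge c$, there is an explicit 3-CNF $F_{d,w}$ in $n$ variables, where $w^d\le n\le w^{cd}$, with these properties.

1. $F_{d,w}$ has a refutation of depth $d$ and size at most $n^c$.
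2. Every refutation of $F_{d,w}$ of $w$-depth at most $d-1$ has size at least $2^{w/c}$.

The case $d=1$ separates $\mathrm{Res}(\log)$ exponentially from bounded-depth Frege on 3-CNFs. Taking $w=d^2$ gives a superpolynomial separation at depth $\Theta(\log n/\log\log n)$. For large constant $d$ the form $2^{n^{\Omega(1/d)}}$ is best possible, because polynomial-size Frege proofs can be converted to depth $d$ and size $2^{n^{O(1/d)}}$ [FPS].

Let $\forall\mathrm{PV}(\mathbb N)$ be the set of universal $\mathrm{PV}(\alpha)$ sentences that are true for every oracle.

**Theorem 2.** For every $k\ge2$ there is a $\forall\Sigma^b_1(\alpha)$ sentence that is provable in $T^{k+1}_2(\alpha)$ but not in $T^k_2(\alpha)+\forall\mathrm{PV}(\mathbb N)$.

Together with the known cases $k<2$, this answers the question.

**Corollary 3.** For every $k\geq 2$, the game induction problem $\mathrm{GI}_{k+1}$ has no relativizing polynomial-time Turing reduction to $\mathrm{GI}_k$.

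*Proof.* The problem $\mathrm{GI}_k$ is provably total in $T^k_2(\alpha)$, and it is many-one complete among such problems [ST]. Any problem that is Turing reducible to it is provably total in $T^k_2(\alpha)+\forall\mathrm{PV}(\mathbb N)$ [KT, Lemma 4]. The problem given by Theorem 2 therefore reduces to $\mathrm{GI}_{k+1}$ but not to $\mathrm{GI}_k$. ∎

The proof of Theorem 1 is self-contained. Beyond basic facts about the theories, Theorem 2 uses only the PLS witnessing theorem of [BK].

### 1.3 The idea

We replace each variable $x$ by a matrix, and read $x$ as "this matrix has a zero row". Substitutions of this kind go back to [Kr]. Their drawback is that they make the axioms deeper.

To keep the axioms narrow, we work with constraints saying that exactly one of at most three variables is true, and we give each constraint a certificate. The certificate is a long chain of shuffles. It leads from a fixed matrix with exactly one zero row to the stacked matrices of the constraint's variables. Narrow clauses check the chain, and depth-1 reasoning recovers the constraint from it.

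For the lower bound we sample the matrices and certificates at random. The dependence on the old variables enters through one entry of each variable's matrix and one shuffle of each chain. These places remain hidden even from someone who sees the whole certificate. This gives a switching lemma with exponentially small failure probability, whereas the fixing lemma of [PT, KT] has polynomially small failure probability.

The certificate is inspired by card-based cryptography [dB] and by Kilian's randomization of group products [Ki]. The switching lemma adapts Razborov's encoding argument [R1], with resampling in place of an injective code. Using random projections to reduce one contradiction to another follows work such as [H].

## 2. The construction

### 2.1 Systems

A *system* $F$ consists of a finite set $X$ of variables and a family of *constraints* $C\subseteq X$ with $1\le|C|\le3$. Each variable lies in at least one and at most three constraints. A constraint is satisfied when exactly one of its members is true.

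We identify $F$ with the 3-CNF that has, for each $C$, the clause $\bigvee C$ and the clauses $\neg x\vee\neg x'$ for distinct $x,x'\in C$. We write $|F|=|X|$.

**Lemma 4.** Let $H$ be a CNF with $q$ nonempty clauses, each of width at most $\lambda$. There is a system $H^\circ$, containing the variables of $H$, with $|H^\circ|\le6\lambda q$ and the following properties.

1. Each variable $v$ of $H^\circ$ has an associated Boolean function $v^*$ of the variables of $H$. For each constraint $C$ there is a clause $K$ of $H$ such that the functions $v^*$, for $v\in C$, depend only on the variables of $K$ and satisfy $C$ whenever $K$ is true.
2. The clauses of $H$ have a depth-0 derivation from $H^\circ$ with $O(\lambda q)$ lines, each of width $O(\lambda)$.

*Proof.* For a variable $y$ with $k$ occurrences, take a path of variables $y_1=y,\bar y_1,y_2,\bar y_2,\dots,y_k,\bar y_k$. Make each consecutive pair a constraint. Put $y_j^*=y$ and $\bar y_j^*=\neg y$.

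Consider a clause $\ell_1\vee\dots\vee\ell_r$. If $\ell_i$ is the $j$th occurrence of $y$, let $n_i$ be whichever of $y_j,\bar y_j$ has $n_i^*=\neg\ell_i$. Using fresh variables $u_i,v_i,p_i,\bar p_i$, add the constraints
$$\{u_i,v_i,n_i\},\quad \{p_{i-1},u_i,\bar p_i\}\quad(1\le i\le r),\qquad \{p_i,\bar p_i\}\quad(1\le i<r),$$
where $p_0$ and $\bar p_r$ are omitted. Put $p_i^*=\ell_1\vee\dots\vee\ell_i$ and $\bar p_i^*=\neg p_i^*$. Let $u_i^*$ say that $\ell_i$ is the first true literal, and let $v_i^*$ say that $\ell_i$ is true but is not the first. This gives (1).

For (2), resolve along each path to get all the clauses $\bar y_j\vee y$ and $y_j\vee\neg y$. These include $n_i\vee\ell_i$, from which we get $\neg u_i\vee\ell_i$. The constraints containing the $p_i$ and $\bar p_i$ give $u_1\vee\dots\vee u_r$; when $r=1$ this is an initial clause. Then $r$ cuts give $\ell_1\vee\dots\vee\ell_r$. ∎

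### 2.2 The jump

Fix $N\ge2$ and a system $F$. We define a CNF $J(F)$. For each $x\in X$ it has an $N\times N$ matrix $M_x$ of fresh variables.

Let $C$ be a constraint and put $R=|C|N$. A *move* is a permutation of $\mathbb Z_R\times\mathbb Z_N$ of the form
$$g(r,i)=(r+\delta,\ i+\epsilon_r),\qquad \delta\in\mathbb Z_R,\quad \epsilon_r\in\mathbb Z_N .$$
Moves form a group. They act on $R\times N$ matrices by carrying the entry at position $p$ to position $g(p)$.

Call a 0/1 matrix *good* if one row is zero and every other row contains exactly one 1. Moves preserve goodness. Moreover,

$$\text{exactly }N\text{ moves take a given good matrix to another given good matrix.}\tag{1}$$

Indeed, the two zero rows determine $\delta$, and the 1s determine every $\epsilon_r$ except the one for the zero row. Fix a good matrix $B$.

The *gadget of $C$* has $R\times N$ matrices of variables $L_0,\dots,L_N$. The matrix $L_N$ is the stack of the $M_x$ for $x\in C$, in a fixed order. The other matrices are fresh.

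The gadget also has fresh variables coding moves $g_1,\dots,g_N$. Each parameter $\delta$ or $\epsilon_r$ is coded by $\lceil\log_2 3N\rceil$ bits, read modulo $R$ or $N$ respectively. The gadget's clauses are:

* unit clauses saying $L_0=B$;
* for each $1\le t\le N$ and position $p=(r,i)$, clauses saying $L_t(g_t(p))=L_{t-1}(p)$. There are two clauses for each setting of the bits of $\delta$ and $\epsilon_r$ in $g_t$.

The CNF $J(F)$ is the union of all gadgets. It has width $O(\log N)$ and $O(N^5|F|)$ clauses. Hence $J(F)^\circ$ is a system with
$$|F|\le|J(F)^\circ|\le N^{O(1)}|F|.$$

## 3. The upper bound

The *cost* of a derivation is the larger of two numbers: the number of lines plus references to premises, and the largest number of symbols in a line. Size is at most the square of cost.

**Lemma 5.** Suppose $F$ has a depth-$d$ refutation of cost at most $Q$, where $Q\ge|F|$. Then $J(F)^\circ$ has a refutation of depth $d+1$ and cost at most $N^{O(1)}Q$. The implicit constant is absolute.

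*Proof.* By Lemma 4 it suffices to refute $J(F)$.

*Step 1: verifying a gadget.* Put $Z_{t,r}=\bigwedge_i\neg L_t(r,i)$, which says that row $r$ of $L_t$ is zero. By induction on $t$ we derive the lines
$$\mathrm{Some}_t:\ \{Z_{t,r}:r\in\mathbb Z_R\},\qquad\qquad \mathrm{Unique}_t:\ \{\neg Z_{t,r},\neg Z_{t,r'}\}\quad(r\ne r').$$
For $t=0$ they follow from the unit clauses.

For the step, fix a bit string $\eta$ for the parameter $\delta$ of $g_t$, and let $K_\eta$ be the clause saying that the bits differ from $\eta$. Fix a row $r$. For each setting of the bits of $\epsilon_r$, the gadget's clauses match the entries of row $r$ of $L_{t-1}$ bijectively with those of row $r+\eta$ of $L_t$. Apply the Or and And rules, and then cut away the bits of $\epsilon_r$. This gives
$$K_\eta\cup\{\neg Z_{t-1,r},\,Z_{t,r+\eta}\}\qquad\text{and}\qquad K_\eta\cup\{Z_{t-1,r},\,\neg Z_{t,r+\eta}\}.$$
Cutting these with the lines for $t-1$ gives the lines for $t$ with $K_\eta$ added. Finally, cut away the bits of $\delta$. The whole derivation has depth 1 and cost $N^{O(1)}$.

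*Step 2: translating formulas.* For each $x$, fix a constraint $C_x$ containing it. Among the formulas $Z_{N,r}$ of the gadget of $C_x$, let $P_x$ be the set of those for rows of $M_x$, and let $P_{\neg x}$ be the set of the others. For each literal $\ell$, Step 1 supplies the lines
$$P_\ell\cup P_{\neg\ell}\qquad\text{and}\qquad\{\neg Z,\neg Z'\}\quad(Z\in P_\ell,\ Z'\in P_{\neg\ell}).$$
Therefore $O(N)$ cuts suffice to

$$\text{derive }\Gamma\cup\{\neg Z'\}\text{ from }\Gamma\cup P_\ell,\text{ for any }Z'\in P_{\neg\ell}.\tag{2}$$

Translate the refutation of $F$ recursively as follows. A literal $\ell$ that is a member of a line or a disjunction is replaced by all members of $P_\ell$. A literal $\ell$ that is a member of a conjunction is replaced by all formulas $\neg Z'$ with $Z'\in P_{\neg\ell}$. This raises depth by at most one, and it commutes with negation on formulas other than literals.

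*Step 3: repairing inferences.* Weakenings, Or inferences and cuts on non-literals remain valid. For an And inference, apply (2) to each premise that supplies a literal. For a cut on a literal $\ell$, apply (2) to one premise for every $Z'\in P_{\neg\ell}$, and cut the results with the other premise.

The translations of $x\vee\neg x$ and of $\bigvee C$ are lines $\mathrm{Some}_N$. For distinct $x,x'\in C$, we derive $P_{\neg x}\cup P_{\neg x'}$ from $P_{\neg x}\cup P_x$ and $P_{\neg x'}\cup P_{x'}$. The argument is the same as for a cut, using the lines $\mathrm{Unique}_N$ of $C$.

Each line grows by a factor $O(N^2)$. Each line or reference to a premise is replaced by $O(N^2)$ lines and references. ∎

## 4. The switching lemma

Fix a system $F$ on variables $X$. A *block* is a variable or a constraint of $F$. The *scope* of a variable $x$ is $\{x\}$, and the scope of a constraint $C$ is $C$.

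A partial assignment $\pi$ to $X$ *settles* $x$ if it assigns $x$. It settles $C$ if it assigns every member of $C$ and satisfies $C$.

### 4.1 Seeds

A *seed* $\omega$ consists of the following data.

1. For each $x$, an $N\times N$ matrix $M_x^0$ with exactly one 1 in each row, and the position $p_x$ of one of these 1s. Let $M_x^1$ be $M_x^0$ with that 1 changed to 0.
2. For each $C$, an index $t_C\in\{1,\dots,N\}$ and a move $g_{C,t}$ for every $t\ne t_C$.
3. For each $C$ and each satisfying assignment $\beta$ of $C$, a move $g_C^\beta$ with this property: when it is inserted at position $t_C$, the product $g_N\cdots g_1$ of the resulting sequence takes $B$ to the stack of the matrices $M_x^{\beta(x)}$.

By (1), each move in item 3 can be chosen in exactly $N$ ways, whatever the other data are. We use the uniform distribution on seeds. Call $p_x$ the *secret* of $x$, and $t_C$ the secret of $C$.

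A seed and a total assignment $a$ to $X$ define a partial assignment $Y_\omega(a)$ to the variables of $J(F)$. Set $M_x=M_x^{a(x)}$. In the gadget of $C$, proceed as follows.

* Set $g_t=g_{C,t}$ for $t\ne t_C$, always coding parameters by their least nonnegative residues.
* For $t<t_C$, compute $L_t$ forwards from $B$.
* For $t\ge t_C$, compute $L_t$ backwards from $L_N$.
* If $a$ satisfies $C$, set $g_{t_C}=g_C^{a|_C}$. Otherwise leave the bits of $g_{t_C}$ unassigned.

We say that $C$ *owns* the bits of $g_{t_C}$. The variable $x$ owns the entry $p_x$ of $M_x$. For each $C\ni x$ and $t_C\le t<N$, it also owns the entry of $L_t$ that $g_N\cdots g_{t+1}$ carries to that entry of $M_x$.

Each variable of $J(F)$ has at most one owner in a given seed. It has at most three *candidates*, meaning blocks that own it in some seed.

An unowned variable has the same value in every $Y_\omega(a)$. An owned variable has a value exactly when $a$ settles its owner, and that value depends only on the restriction of $a$ to the owner's scope.

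For partial $\pi$, we can therefore let $Y_\omega(\pi)$ assign these values to the unowned variables and to those whose owner is settled by $\pi$. Then $\pi\subseteq\pi'$ implies $Y_\omega(\pi)\subseteq Y_\omega(\pi')$. Also,

$$\text{if }\pi\text{ settles }C,\text{ then }Y_\omega(\pi)\text{ assigns the whole gadget of }C\text{ and satisfies it.}\tag{3}$$

### 4.2 Secrets stay hidden

Let $\sigma$ be a partial assignment to $X$. It may violate constraints. The *$\sigma$-view* of a seed consists of:

* for each $x$ settled by $\sigma$, the matrix $M_x^{\sigma(x)}$;
* for each other $x$, both $M_x^0$ and $M_x^1$;
* for each $C$ settled by $\sigma$, the sequence of $N$ moves obtained by inserting $g_C^{\sigma|_C}$ at position $t_C$, without the index $t_C$;
* for each other $C$, the index $t_C$, the moves $g_{C,t}$, and the moves $g_C^\beta$ for those $\beta$ that are consistent with $\sigma$.

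A *$\sigma$-class* is the set of all seeds with a given $\sigma$-view.

**Lemma 6.** Every $\sigma$-class has the following properties.

* **(a)** For each total $a\supseteq\sigma$, the assignment $Y_\omega(a)$ is the same for all $\omega$ in the class.
* **(b)** A block not settled by $\sigma$ owns the same variables for all $\omega$ in the class.
* **(c)** Let $b_1,\dots,b_e$ be distinct blocks settled by $\sigma$, and let $y_1,\dots,y_e$ be variables of $J(F)$. For uniform $\omega$ in the class, the probability that $b_i$ owns $y_i$ for every $i$ is at most $N^{-e}$.

*Proof.* (a) The view contains every $M_x^{a(x)}$. For a settled $C$ it contains the whole sequence of moves, and $L_t=g_t\cdots g_1B$ for all $t$. For any other $C$ it contains all the data used to define $Y_\omega(a)$ on the gadget.

(b) If $C$ is unsettled, then $t_C$ is in the view. If $x$ is unsettled, then so is every constraint $C$ containing it. The view therefore determines $p_x$, each such $t_C$, and the moves after position $t_C$.

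(c) Given the view, the secret of each settled block has $N$ possible values:

* if $\sigma(x)=0$, then $p_x$ is one of the $N$ ones of $M_x^0$;
* if $\sigma(x)=1$, then $p_x$ is one of the $N$ positions in the zero row of $M_x^1$;
* if $C$ is settled, then $t_C$ is one of the $N$ indices.

Choose these secrets arbitrarily. Together with the view, they determine items 1 and 2 of the seed, and the moves $g_C^\beta$ for $\beta$ consistent with $\sigma$.

These moves meet the requirement in item 3. Indeed, for such $\beta$, both the full sequence of moves and the target stack are determined by the view, so they do not depend on the chosen secrets.

Each remaining $g_C^\beta$ can be chosen in exactly $N$ ways, by (1). So every choice of secrets extends to the same number of seeds in the class. The secrets of the settled blocks are therefore independent and uniform.

Finally, given the view and a variable $y$, at most one value of the secret of a settled block $b$ allows $b$ to own $y$. This is clear if $y$ is a bit of a move or an entry of some $M_x$. Suppose $y$ is an entry of $L_t$ in the gadget of $C$, with $t<N$. If $C$ is unsettled and $t<t_C$, then $y$ is unowned. Otherwise the view gives $g_{t+1},\dots,g_N$, and the secret must be the position to which these moves carry $y$. ∎

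### 4.3 Switching

A partial assignment *satisfies* a term if it makes all the term's literals true. We identify a leaf of a decision tree with the partial assignment leading to it.

Let $D$ be a DNF in the variables of $J(F)$. A decision tree over $X$ *represents $D$ under $\omega$* if:

* at each leaf $\pi$ labelled 1, $Y_\omega(\pi)$ satisfies a term of $D$;
* at each leaf $\pi$ labelled 0, no $Y_\omega(\pi')$ with $\pi'\supseteq\pi$ satisfies a term of $D$.

**Lemma 7 (switching lemma).** Let $1\le s\le W$ and $N\ge2^{30}W^2$. Let $D$ be a DNF whose terms have at most $W$ literals. With probability at least $1-2^{-s}$ over $\omega$, some decision tree of depth at most $21s$ represents $D$ under $\omega$.

The bound does not depend on the size of $F$.

*Proof.* Write $D=D_1\vee D_2\vee\cdots$. For $U\subseteq X$, let $U^+$ be the union of the constraints that meet $U$. Then $U\subseteq U^+$ and $|U^+|\le7|U|$.

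**The tree.** Start with $\pi=\emptyset$ and repeat the following.

1. If no term is satisfied by any $Y_\omega(a)$ with $a\supseteq\pi$ total, output 0.
2. Otherwise let $D_j$ be the first such term, and take the lexicographically first such $a$ for it. Let $O$ be the set of blocks that own a variable of $D_j$ and are not settled by $\pi$. If $O=\emptyset$, output 1.
3. Otherwise let $U$ be the union of the scopes of the blocks in $O$, and put $\sigma=a|_U$. Query all unassigned variables in $U^+$ and add the answers to $\pi$.

A pass through all three steps is a *round*. Since $Y_\omega(a)$ assigns all variables of $D_j$, the assignment $\sigma$ settles every block of $O$. It is consistent with the value of $\pi$ at the start of the round. No block of $O$ has its scope inside the domain of that $\pi$, since $\pi$ would then settle it.

Thus every round makes a new query. The procedure terminates, and the tree represents $D$.

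The sets $U$ in different rounds on one branch are disjoint. For if a scope meets an earlier set $U$, then it lies inside $U^+$ and has already been queried completely.

**Records.** A *record* is a sequence
$$\rho=(j_i,O_i,\sigma_i,\pi_i)_{i=1}^m$$
that describes the first $m$ rounds on some branch for some seed. Here $\pi_i$ is the assignment after round $i$, and $\pi_0=\emptyset$. Let $\Omega_\rho$ be the set of seeds for which $\rho$ occurs. The *weight* of $\rho$ is $\sum_i|O_i|$.

A round with $|O|=e$ makes at most $21e$ queries. Given the previous rounds, the index $j$ and the number $e$, the number of possibilities for $(O,\sigma,\pi)$ is at most
$$(3W)^e\,2^{3e}\,2^{21e}\le(2^{26}W)^e.\tag{4}$$
Here we use that $O$ consists of candidates for variables of $D_j$.

For a fixed record $\rho$, define random seeds $\omega_0,\dots,\omega_m$. Choose $\omega_0$ uniformly, and choose $\omega_i$ uniformly in the $\sigma_i$-class of $\omega_{i-1}$.

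The probability of a possible sequence is the reciprocal of the number of seeds, divided by the sizes of the $m$ classes involved. So the same distribution is obtained backwards: choose $\omega_m$ uniformly, and then $\omega_{i-1}$ uniformly in the $\sigma_i$-class of $\omega_i$.

Let $\mu(\rho)$ be the probability that both of the following hold for all $1\le i\le m$.

* $\mathsf{First}_i$: the first term satisfied by $Y_{\omega_{i-1}}(\pi_{i-1})$ is $D_{j_i}$.
* $\mathsf{Hit}_i$: in $\omega_i$, each block of $O_i$ owns a variable of $D_{j_i}$.

**Claim A.** For $e\ge1$, the sum of $\mu(\rho)$ over all records of weight $e$ is at most $2^{e-1}16^{-e}$.

Fix a record $\rho$ with $m\ge0$ rounds, and consider its extensions $\rho'$ by one round with $|O_{m+1}|=e'$. The distribution of $\omega_0,\dots,\omega_m$ is the same for all of them.

Given these seeds, $\mathsf{First}_{m+1}$ holds for at most one index $j$. For each extension with that index, Lemma 6(c) and a union bound show that $\mathsf{Hit}_{m+1}$ has conditional probability at most $(W/N)^{e'}$. By (4),
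$$\sum_{\rho'}\mu(\rho')\le(2^{26}W^2/N)^{e'}\mu(\rho)\le16^{-e'}\mu(\rho).$$
Iterate this inequality and sum over the $2^{e-1}$ compositions of $e$. This proves Claim A.

**Claim B.** If $\rho$ has $m\le W$ rounds, then $\Pr[\Omega_\rho]\le2\mu(\rho)$.

Fix $\omega_m=\omega\in\Omega_\rho$ and generate the other seeds backwards. It suffices to show that all the events $\mathsf{First}_i$ and $\mathsf{Hit}_i$ hold together with probability at least $1/2$.

The $\sigma_l$ have disjoint domains, so each block is settled by at most one of them. A block of $O_i$ is therefore not settled by $\sigma_{i+1},\dots,\sigma_m$. By Lemma 6(b), it owns the same variables in $\omega_i$ as in $\omega$. Hence $\mathsf{Hit}_i$ always holds.

Consider pairs $(y,b)$ in which $y$ occurs in one of $D_{j_1},\dots,D_{j_m}$ and $b$ is a candidate for $y$ settled by some $\sigma_l$. Call the pair a *collision* if $b$ owns $y$ in $\omega_{l-1}$. There are at most $3W^2$ pairs, and by Lemma 6(c) each is a collision with probability at most $1/N$. So with probability at least $1/2$ there is no collision. We show that in this case every $\mathsf{First}_i$ holds.

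The assignments $\pi_{i-1},\sigma_i,\dots,\sigma_m$ are pairwise consistent. Let $a$ be a total assignment extending them. Lemma 6(a) gives
$$Y_{\omega_{i-1}}(\pi_{i-1})\subseteq Y_{\omega_{i-1}}(a)=Y_{\omega_i}(a)=\dots=Y_\omega(a).$$
The last assignment satisfies $D_{j_i}$, because $a$ extends $\pi_{i-1}\cup\sigma_i$. It satisfies no earlier term, by the choice of $j_i$. It remains to show that $Y_{\omega_{i-1}}(\pi_{i-1})$ assigns every variable $y$ of $D_{j_i}$.

Suppose not. Then in $\omega_{i-1}$ some such $y$ is owned by a block $b$ that $\pi_{i-1}$ does not settle. There are two cases.

* Some $\sigma_l$ with $l\ge i$ settles $b$. By Lemma 6(b), $b$ owns $y$ in $\omega_{l-1}$. This is a collision.
* No $\sigma_l$ with $l\ge i$ settles $b$. By Lemma 6(b), $b$ owns $y$ in $\omega$. Then $b\in O_i$, so $\sigma_i$ settles $b$.

Both cases are contradictory, which proves Claim B.

**Conclusion.** If the tree has depth greater than $21s$, some branch has weight at least $s$. Its shortest initial record of weight at least $s$ has at most $s\le W$ rounds. By the two claims, the probability of this is at most
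$$2\sum_{e\ge s}2^{e-1}16^{-e}=\sum_{e\ge s}8^{-e}\le2^{-s}.\qquad∎$$

## 5. The lower bound

From now on, every CNF is regarded as containing $y\vee\neg y$ for each of its variables. We treat partial assignments as sets of literals.

### 5.1 Consistency

A CNF $G$ is *$m$-consistent* if there is a nonempty family $\mathcal H$ of partial assignments, closed under subsets, with this property:

> For each $\gamma\in\mathcal H$ with $|\gamma|<m$ and each clause $K$ of $G$, there is a literal $\ell\in K$ with $\gamma\cup\{\ell\}\in\mathcal H$.

In particular, no member of $\mathcal H$ of size less than $m$ falsifies a clause. This is essentially the dynamic satisfiability of [EGM]; compare [AD].

An *$h$-reduction from $G$ to $G'$* assigns to each variable $v$ of $G'$ a Boolean function $\hat v$ of the variables of $G$. Each clause $K$ of $G'$ must satisfy one of two conditions.

* **(i)** $K$ is also a clause of $G$, and $\hat v=v$ for its variables.
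* **(ii)** There is a decision tree of depth at most $h$ in which every leaf either falsifies a clause of $G$ or forces $\hat\ell=1$ for some $\ell\in K$.

**Lemma 8.** Let $h,m\ge1$. If $G$ is $2hm$-consistent and there is an $h$-reduction from $G$ to $G'$, then $G'$ is $m$-consistent.

*Proof.* Let $\mathcal H$ be the family for $G$. Put a set of literals $\gamma'$ in $\mathcal H'$ if one can choose, for each $\ell\in\gamma'$, an assignment of size at most $h$ forcing $\hat\ell=1$, so that the union $\gamma$ of these assignments lies in $\mathcal H$. Such a $\gamma'$ contains no complementary literals. The family $\mathcal H'$ is nonempty and closed under subsets.

Suppose $|\gamma'|<m$, so that $|\gamma|\le h(m-1)$, and let $K$ be a clause of $G'$. In case (i), extend $\gamma$ within $\mathcal H$ by a literal $\ell\in K$. In case (ii), use the clauses $y\vee\neg y$ to extend $\gamma$ within $\mathcal H$ by a branch of the tree. The result has size at most $hm$, so it falsifies no clause of $G$. The branch therefore forces $\hat\ell=1$ for some $\ell\in K$. In both cases $\gamma'\cup\{\ell\}\in\mathcal H'$. ∎

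### 5.2 Adding circuits

Fix an integer $w$ larger than a suitable absolute constant, and put
$$s=\lfloor w/21\rfloor,\qquad N=w^3.$$

A *$d$-extension* of a CNF $G$ adds fewer than $2^s$ new variables, called *gates*. Each gate has a level in $\{0,\dots,d\}$. The following clauses are added.

* Each gate $z$ of level 0 has a decision tree $\phi_z$ of depth at most $w$ over the variables of $G$. We add every clause of width at most $w+1$, in the variables of $G$ and the level-0 gates, that is implied by the equations $z=\phi_z$. These are the *basic* clauses.
* Each gate $z$ of positive level has a set $I_z$ of *inputs*, which are literals on gates of lower level. We add the *short* clauses $\neg\ell\vee z$ for $\ell\in I_z$, and the *long* clause $\neg z\vee\bigvee I_z$.

Call $G$ *$(d,m)$-robust* if every $d$-extension of $G$ is $m$-consistent.

**Lemma 9.** If $d\ge1$ and $G$ is $(d,5)$-robust, then every refutation of $G$ of $w$-depth at most $d-1$ has size at least $2^{s-1}$.

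*Proof.* Suppose there is a smaller refutation. We may assume that its cut formulas occur in it, since any other cut is a weakening.

Give each subformula $\varphi$ a literal $[\varphi]$ on a gate, with $[\neg\varphi]=\neg[\varphi]$. For $w$-depth 0, use a level-0 gate computing the formula. Otherwise let $[\bigvee\Phi]$ be a gate with inputs $[\varphi]$ for $\varphi\in\Phi$, whose level is the $w$-depth of $\bigvee\Phi$. Give each line $\Gamma$ a gate $z_\Gamma$ of level $d$, with inputs $[\varphi]$ for $\varphi\in\Gamma$.

This is a $d$-extension. The short and long clauses are also present for disjunctions of $w$-depth 0, as basic clauses. So are the clauses $\neg\ell\vee[\ell]$ for literals $\ell$.

Let $\mathcal H$ witness 5-consistency. Call a line $\Gamma$ *deniable* if $\{\neg z_\Gamma\}\in\mathcal H$. The empty line is deniable, by its long clause. Let $\Gamma$ be the first deniable line.

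We extend $\{\neg z_\Gamma\}$ within $\mathcal H$, never exceeding four literals. By the short clauses, no such extension contains $[\varphi]$ for any $\varphi\in\Gamma$.

If $\Gamma$ is initial, we can add a literal $\ell\in\Gamma$ and then add $[\ell]$, which is a contradiction. Otherwise we select a premise $\Delta$ as follows.

* *Weakening:* take the premise.
* *Cut on $\varphi$:* add $[\varphi]$ or $\neg[\varphi]$, and take the premise whose cut formula is made false.
* *Or:* add $\neg[\bigvee\Phi]$, and take the premise.
* *And:* add $\neg[\bigwedge\Phi]$. Use the long clause of the dual disjunction to add $\neg[\varphi]$ for some $\varphi\in\Phi$, and take the premise for $\varphi$.

Now no literal $[\varphi]$ with $\varphi\in\Delta$ can be added. So the long clause of $z_\Delta$ lets us add $\neg z_\Delta$. Thus the earlier line $\Delta$ is deniable, a contradiction. ∎

**Lemma 10.** If a system $F$ is $(d,w^3m)$-robust, then $J(F)^\circ$ is $(d+1,m)$-robust.

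*Proof.* Let $E'$ be a $(d+1)$-extension of $J(F)^\circ$. We construct a $d$-extension $E$ of $F$ and an $O(w^2\log w)$-reduction from $E$ to $E'$. Since $w$ is large, Lemma 8 then gives the result.

*The extension.* Let $\lambda=O(\log w)$ be the width of $J(F)$, and put $W=w\lambda$. Then $N\ge2^{30}W^2$. Call a gate of $E'$ *low* if its level is 0 or 1. We give each low gate $z$ a DNF $D_z$ of width at most $W$ in the variables of $J(F)$.

* If $z$ has level 0, substitute the functions $v^*$ of Lemma 4 into $\phi_z$. This gives a decision tree $\tau_z$ of depth at most $W$. The terms of $D_z$ are its accepting branches.
* If $z$ has level 1, each input is a literal on a level-0 gate $z'$. The terms of $D_z$ are the branches of the trees $\tau_{z'}$ that make the corresponding input true.

There are fewer than $2^s$ gates. By Lemma 7, there is a seed $\omega$ under which every $D_z$ is represented by a tree $\psi_z$ of depth at most $21s\le w$. Fix this seed.

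Let $E$ have the same gates as $E'$. Each low gate $z$ now has level 0, with tree $\psi_z$. Every other gate keeps its inputs and drops by one level. This is a $d$-extension of $F$. In the rest of the proof, levels refer to $E'$.

*The reduction.* Put $\hat z=z$ for every gate. For a variable $v$ of $J(F)^\circ$, let $\hat v(a)$ be $v^*$ evaluated at $Y_\omega(a)$, with unassigned variables set to 0.

The trees required by condition (ii) use the procedures below. They stop as soon as the current assignment $\pi$ falsifies a clause of $E$. We write $Y_\omega(\pi)$ for $Y_\omega(\pi|_X)$.

* To *read a variable of $J(F)$*, choose a constraint whose gadget contains it and query all members of that constraint. Unless we stop, (3) shows that $Y_\omega(\pi)$ assigns the variable.
* To *read a variable $v$ of $J(F)^\circ$*, read the at most $\lambda$ variables on which $v^*$ depends. This determines $\hat v$.
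* To *read a low gate $z$*, follow $\psi_z$ and query $z$. If they disagree, a basic clause of $E$ is falsified and we stop. If $z$ has level 0, also follow $\tau_z$, reading its variables.

In the last case, unless we stop, $\tau_z$ and $\psi_z$ give the same answer. If $\psi_z$ gives 1, then $Y_\omega(\pi)$ satisfies an accepting branch of $\tau_z$. If $\tau_z$ gives 1, then $Y_\omega(\pi)$ satisfies a term of $D_z$, so $\psi_z$ cannot give 0.

Each procedure makes $O(W)$ queries. We now check every kind of clause of $E'$.

1. *A clause from a constraint of $J(F)^\circ$.* Take the clause $K$ of $J(F)$ supplied by Lemma 4(1). Query the constraint of $F$ whose gadget contains $K$. Unless we stop, (3) shows that all variables of $K$ are determined and $K$ is true. By Lemma 4(1), a literal of the given clause is forced true.
2. *A clause $v\vee\neg v$.* Read $v$, or simply query it if it is a gate.
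3. *A basic clause.* Read its at most $w+1$ variables. Their values are now determined, and the gates among them agree with their defining trees. So one of its literals is forced true.
4. *A short clause $\neg\ell\vee z$, with $z$ of level 1.* Read both gates. If $\ell$ is true, then $Y_\omega(\pi)$ satisfies a term of $D_z$, so $z$ is true.
5. *The long clause of a gate $z$ of level 1.* Read $z$. If it is false, we are done. If it is true, then $Y_\omega(\pi)$ satisfies a term of $D_z$ coming from some input $\ell$. Read the gate of $\ell$. Unless we stop, $\ell$ is true.
6. *A short or long clause of a gate of higher level.* This is a clause of $E$, so condition (i) holds.

All the trees have depth $O(wW)=O(w^2\log w)$. ∎

### 5.3 Proof of Theorem 1

We start from the ordering principle, which is known to have short resolution refutations [St] but no narrow ones [BG]. We check the version needed here.

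Put $k=\lceil(6d+6)\log_2w\rceil$ and $V=2^k$. The CNF $\mathrm{OP}$ has variables $x_{ij}$ for $0\le i,j<V$, and $k$ bits coding a point $f(j)<V$ for each $j$. Its clauses are
$$\neg x_{jj},\qquad \neg x_{ij}\vee\neg x_{jl}\vee x_{il}\quad(j\ne i,l),\qquad (f(j)\ne i)\vee x_{ij}.$$
It has $O(V^3)$ clauses and width $k+1$.

*A short refutation.* Let $K(m,j)=\bigvee_{i<m}x_{ij}$. Cutting the bits of $f(j)$ gives $K(V,j)$. For $j<m$, the clause $K(m+1,m)$, the unit $\neg x_{mm}$ and transitivity give $\neg x_{mj}\vee K(m,j)$. A cut with $K(m+1,j)$ then gives $K(m,j)$. Eventually we reach $K(1,0)=x_{00}$, which contradicts $\neg x_{00}$. This refutation has depth 0 and cost $V^{O(1)}$.

*Consistency.* Let $\mathcal H$ consist of the partial assignments $\gamma$ that extend to a total assignment with two properties:

* the $x_{ij}$ describe a strict linear order $\prec$;
* $f(j)\prec j$ whenever $\gamma$ assigns a bit of $f(j)$.

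Suppose $|\gamma|<V/4$, and fix such a total assignment. Each literal of $\gamma$ concerns at most two points: $i$ and $j$ for $x_{ij}$, and $j$ and $f(j)$ for a bit of $f(j)$.

Let a clause be given. If it mentions $f(j)$ and $\gamma$ assigns no bit of $f(j)$, choose a point $i\ne j$ that no literal of $\gamma$ concerns. Move $i$ to the bottom of the order and set $f(j)=i$. In every case, the total assignment now satisfies the clause, and a true literal of the clause can be added to $\gamma$. So $\mathrm{OP}$ is $(V/4)$-consistent.

*The formulas.* Define
$$G_0=\mathrm{OP}^\circ,\qquad G_{i+1}=J(G_i)^\circ,\qquad F_{d,w}=G_d.$$

There is a $2w^2(k+1)$-reduction from $\mathrm{OP}$ to any 0-extension of $G_0$. Map each variable $v$ to $v^*$, and each gate $z$ to $\phi_z$ composed with these functions. For a clause from a constraint, use Lemma 4(1). For any other clause, evaluate the images of its at most $w+1$ variables.

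We have $\sqrt V\ge w^{3d+3}$, and $\sqrt V\ge16(k+1)$ because $w$ is large. Hence
$$V/4\ge 2\cdot2w^2(k+1)\cdot w^{3d+1}.$$
By Lemma 8, $G_0$ is $(0,w^{3d+1})$-robust. Applying Lemma 10 $d$ times gives

$$F_{d,w}\text{ is }(d,w)\text{-robust}.\tag{5}$$

Lemma 9 now gives part 2 of the theorem.

The number of variables of $F_{d,w}$ satisfies
$$w^d\le V\le n\le V^{O(1)}N^{O(d)}=w^{O(d)}.$$
By Lemmas 4 and 5, $F_{d,w}$ has a depth-$d$ refutation of cost $V^{O(1)}N^{O(d)}$. Its size is therefore $w^{O(d)}\le n^{O(1)}$, with absolute constants. This proves part 1. ∎

## 6. Proof of Theorem 2

Fix $d\ge1$. We separate $T^{d+2}_2(\alpha)$ from $T^{d+1}_2(\alpha)$ by a reflection principle of the kind used in [ST]. The passage from propositional lower bounds to unprovability is standard. We give the details to make the levels explicit.

### 6.1 The sentence

For a parameter $a\geq 1$, let the oracle code a truth assignment and a *table* with $a$ nodes and $a$ lines.

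Each node has a rank in $\{0,\dots,d\}$. A node of rank 0 carries a literal, and any other node carries a connective. The table has a child relation on nodes, and a pointer from each node to its dual.

The table also specifies which nodes belong to each line. Each line names a rule and points to its cut or principal node and to its premises. An And inference has one premise pointer for each child. An initial line points to three of its members, all of rank 0 and not necessarily distinct.

The table is *correct* if the following hold.

* Children have smaller rank than their parents.
* Duality is an involution that preserves rank and the child relation, negates literals, and exchanges the two connectives.
* Premises precede conclusions, and the pointers satisfy the conditions above and those of the named rule.
* The last line is empty.

Correctness is a $\Pi^b_1(\alpha)$ property. Let $\mathrm{Rfn}_d$ be the $\forall\Sigma^b_1(\alpha)$ sentence:

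> For every $a\ge1$, if the table is correct, then some initial line points to three false literals.

**$T^{d+2}_2(\alpha)$ proves $\mathrm{Rfn}_d$.** By recursion on the standard number $j\le d$, define truth for nodes of rank at most $j$ by a Boolean combination of $\Sigma^b_j(\alpha)$ formulas. The same recursion shows that dual nodes have opposite truth values.

Suppose the table is correct and each initial line points to a true literal. The statement "every line up to $i$ has a true member" is $\Pi^b_{d+2}(\alpha)$. It holds for the first line and passes from $i$ to $i+1$. Since $T^{d+2}_2(\alpha)$ proves $\Pi^b_{d+2}(\alpha)$ induction, the last line has a true member. This is a contradiction.

### 6.2 Unprovability

We use the relativized PLS witnessing theorem in the following form.

**Theorem (Buss–Krajíček [BK]).** Suppose $T^1_2(\alpha)\vdash\forall a\,\exists y\,\theta(a,y)$, where $\theta$ is a quantifier-free $\mathrm{PV}(\alpha)$ formula. Then there are polynomial-time oracle functions $\kappa,\nu,o$ with the following properties. For each $a$, the function $\nu(a,\cdot)$ maps the strings of some length polynomial in $|a|$ to strings of the same length. The function $\kappa$ takes values in $\mathbb N$. For every oracle and every such string $u$,
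$$\kappa(a,\nu(a,u))<\kappa(a,u)\quad\text{or}\quad\theta(a,o(a,u)).\tag{6}$$

Suppose, for a contradiction, that $T^{d+1}_2(\alpha)+\forall\mathrm{PV}(\mathbb N)$ proves $\mathrm{Rfn}_d$.

*Reducing to $T^1_2$.* The proof uses induction for finitely many formulas. By pairing variables and adding dummy quantifiers, write each of them as $\chi_{d+1}$, where $\chi_0$ is quantifier-free and
$$\chi_j(\bar u)=\exists v<t_j(\bar u)\ \neg\chi_{j-1}(\bar u,v),$$
with bounds $t_j$ that do not depend on the oracle.

For each such formula, introduce oracle predicates $P_0,\dots,P_d$ and polynomially bounded oracle functions $f_1,\dots,f_d$. Give them the universal axioms
$$P_0(\bar u)\leftrightarrow\chi_0(\bar u),\tag{7}$$
$$v<t_j(\bar u)\wedge\neg P_{j-1}(\bar u,v)\ \to\ P_j(\bar u),\tag{8}$$
$$P_j(\bar u)\ \to\ f_j(\bar u)<t_j(\bar u)\wedge\neg P_{j-1}(\bar u,f_j(\bar u)).\tag{9}$$
All these symbols can be coded into one oracle, with functions given by their bits.

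The axioms imply $P_j\leftrightarrow\chi_j$, so each induction formula becomes equivalent to a $\Sigma^b_1$ formula. Thus $T^1_2$ in the enlarged language proves $\forall a\,\exists y\,\theta(a,y)$, where $\theta$ says that $y$ is one of:

* a witness to $\mathrm{Rfn}_d$ at $a$;
* a counterexample to one of (7)–(9);
* a counterexample to one of the finitely many sentences used from $\forall\mathrm{PV}(\mathbb N)$.

The third alternative never occurs. We take $\theta$ to query all values mentioned in the instance it checks. Obtain $\kappa,\nu,o$ as in (6).

*Building an extension.* Take $w$ large. Fix the table to code the short depth-$d$ refutation of $F_{d,w}$, padded to a suitable $a=w^{O(d)}$. Each initial line points to the literals of the clause justifying it. Leave free only those bits of $\alpha$ that assign the variables of $F_{d,w}$.

The computations in (6) make $(\log w)^{O(1)}$ queries, each of length $(\log w)^{O(1)}$. Introduce a gate $P_j(\bar u)$ of level $j$ whenever $P_j(\bar u)$ or $f_j(\bar u)$ can be queried. For $j\ge1$, its inputs are the literals $\neg P_{j-1}(\bar u,v)$ with $v<t_j(\bar u)$. Close the set of gates under taking inputs. The tree of $P_0(\bar u)$ computes $\chi_0(\bar u)$.

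There are $2^{(\log w)^{O(1)}}<2^s$ gates, and the trees have depth less than $w$. So this is a $d$-extension of $F_{d,w}$. By (5), some family $\mathcal H$ witnesses that it is $w$-consistent.

*Answering queries.* An answer to a query about a variable or a gate is *supported* by the corresponding literal. An answer $f_j(\bar u)=v$ is supported by $\neg P_j(\bar u)$. If $v<t_j(\bar u)$, it is also supported by $\neg P_{j-1}(\bar u,v)$.

Call a set of answers to fewer than $w$ distinct queries *safe* if one can choose a supporting literal for each answer so that the chosen literals form a member of $\mathcal H$.

Subsets of safe sets are safe. A safe set with fewer than $w-1$ members can be extended to answer any new query. For a variable or gate $z$, use the clause $z\vee\neg z$. For $f_j(\bar u)$, use the long clause of $P_j(\bar u)$, answering 0 if the literal obtained is $\neg P_j(\bar u)$.

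No safe set contains an accepting computation of $\theta$:

* The table is correct, so a witness to $\mathrm{Rfn}_d$ would falsify a clause of $F_{d,w}$.
* A counterexample to (7) would falsify a basic clause.
* A counterexample to (8) would falsify a short clause.
* A counterexample to (9) would contradict every possible support for the answer to $f_j(\bar u)$.

Now choose a string $u$ and a computation of $\kappa(a,u)$ whose answers form a safe set, so that the output is as small as possible. Extend this safe set to cover all the computations in (6). This is possible because they make only $(\log w)^{O(1)}$ queries.

The answers used to compute $\kappa(a,\nu(a,u))$ form a safe set. By minimality, the first alternative of (6) fails. The answers extend to a total oracle, so the second alternative holds. Our safe set therefore contains an accepting computation of $\theta$, a contradiction.

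Taking $k=d+1$ proves Theorem 2. ∎
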